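\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=28mm]{geometry}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{mcor}[mthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cJ}{\mathcal J}
\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Hom}{Hom}

\title[Minimal models beyond log canonical pairs]{Minimal models beyond
log canonical pairs: a rationality criterion and a counterexample}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the existence of log minimal models from log canonical pairs
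to adjoint divisors whose boundary is only a positive combination of
rational pseudo-effective classes. This covers generalized lc pairs with
arbitrary real nef part and rational adjoint class, generalized klt pairs
satisfying numerical non-vanishing, and all pseudo-effective $\Q$-divisors
on klt Calabi--Yau pairs. The proof uses a recent theorem of OpenAI on
valuations. Independently of that theorem, we show that the rationality
hypothesis cannot be removed. There is a smooth projective threefold $X$
with $K_X$ effective and a nef $\R$-divisor $P$ such that $K_X+P$ has no
minimal model. Thus existence of minimal models and termination of flips
are false for arbitrary generalized klt pairs.
\end{abstract}

\maketitle

\section{Introduction}

We work over $\C$. A \emph{generalized pair} $(X,B+M)$ consists of a normal
projective variety $X$, an $\R$-divisor $B\ge0$, and a nef $\R$-divisor
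$M_W$ on a resolution $p\colon W\to X$, such that $M=p_*M_W$ and $K_X+B+M$
is $\R$-Cartier \cite{BZ}. It is \emph{NQC} if $M_W$ is a non-negative
combination of nef $\Q$-divisors.

\subsection{Previous results}
Hashizume \cite{Ha} proved that non-vanishing for smooth projective
$n$-folds implies non-vanishing and the existence of log minimal models
for projective lc pairs of dimension at most $n$. For minimal models,
Lazi\'c--Tsakanikas \cite{LT1,LT2} and Tsakanikas--Xie \cite{TX} weakened
the hypothesis to the existence of minimal models of smooth varieties,
and extended the conclusion to NQC generalized lc pairs.

In 2026 OpenAI announced log abundance \cite{OAI}. Following OpenAI's
work, Hacon and Wang \cite{HW} proved termination with scaling for compact
K\"ahler klt pairs with rational boundary. Hu and Liu \cite{HL} deduced
from a theorem of OpenAI that pseudo-effective K\"ahler lc pairs with real
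boundary have good minimal models. Granting these preprints, both
conclusions of Hashizume's theorem hold unconditionally, and
pseudo-effective NQC generalized lc pairs have minimal models.

Much less is known without the NQC hypothesis. Minimal models exist for
generalized klt pairs under a bigness assumption \cite{BCHM,BZ}. Hu
\cite{Hu} constructs them from a Zariski decomposition under an additional
effectivity hypothesis, and notes that the general case is open even in
dimension three. Hacon and Xie \cite[\S1]{HX} expect that bigness can be
dropped. Hacon and Wang record termination with scaling for generalized
klt pairs as open, and conjecture that all sequences of generalized lc
flips terminate \cite[Conjecture~1.3]{HW}.

\subsection{New results}
Let $(X,S)$ be a projective $\Q$-factorial dlt pair with $S$ reduced,
possibly zero. Its \emph{strata} are $X$ and its lc centres. We use the
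following terms.
\begin{itemize}
\item An $\R$-divisor $L$ is \emph{log pseudo-effective} if for every ample
$\R$-divisor $H$ there is an effective $G\equiv L+H$ whose support contains
no stratum.
\item $\Eff^+(X,S)\subset N^1(X)_\R$ is the convex cone generated by the
log pseudo-effective $\Q$-divisors. For any normal projective $X$,
$\Eff^+(X)$ is the convex cone generated by the pseudo-effective Cartier
divisors. We do not take closures.
\item An $\R$-divisor $\Theta$ is \emph{mild} if there is $\eta>0$ such
that for every ample $\R$-divisor $H$ there is an effective
$G\equiv\Theta+H$ with $(X,S+(1+\eta)G)$ lc.
\end{itemize}
It suffices to test these conditions on arbitrarily small $H$, since one
can add a general ample divisor. A mild divisor is log pseudo-effective.

\begin{mthm}\label{A}
Let $(X,S)$ be as above, and let $\Theta$ be a mild $\R$-divisor with class
in $\Eff^+(X,S)$. Then one can run the $(K_X+S+\Theta)$-MMP with scaling of
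an ample divisor, and every such MMP terminates.
\end{mthm}

Here $\Theta$ need not be effective, nor the sum of an effective divisor
and the push-forward of a nef divisor.

\begin{mcor}\label{B}
Let $(X,B+M)$ be a generalized lc pair with $D=K_X+B+M$ pseudo-effective.
It has a log minimal model in each of the following cases.
\begin{enumerate}
\item The pair is NQC.
\item $D$ is numerically equivalent to a $\Q$-Cartier $\Q$-divisor.
\item The pair is generalized klt and $D\in\Eff^+(X)$. This holds, for
instance, if $D$ is numerically equivalent to an effective $\R$-Cartier
divisor.
\item The pair is generalized klt, $X$ is $\Q$-factorial, and
$B+M\in\Eff^+(X)$.
\end{enumerate}
\end{mcor}

Case (1) is the known case, and it contains the minimal model statement of
\cite{Ha}. Cases (2)--(4) are new and allow an arbitrary real nef part.
Case (3) extends to such pairs Birkar's principle \cite{Bi}, on which
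\cite{Ha} rests, that non-vanishing implies the existence of a minimal
model.

\begin{mcor}\label{C}
Let $(X,B)$ be a projective $\Q$-factorial klt pair and let
$L\in\Eff^+(X)$. Let $c(L)$ be the supremum of the numbers $c$ such that
for every ample $H$ there is an effective $G\equiv L+H$ with $(X,B+cG)$ lc.
Then $c(L)>0$, and for $0<s<c(L)$ every $(K_X+B+sL)$-MMP with ample scaling
terminates. In particular:
\begin{enumerate}
\item If $K_X+B\equiv0$, then every pseudo-effective $\Q$-divisor $L$
becomes nef after finitely many steps of an $L$-MMP.
\item The same holds for $L=-(K_X+B)$ if this is a pseudo-effective
$\Q$-divisor with $c(L)>1$.
\end{enumerate}
\end{mcor}

The rationality hypothesis in Theorem \ref{A} cannot be removed, even for
smooth varieties with zero boundary.

\begin{mthm}\label{D}\leavevmode
\begin{enumerate}
\item There are a smooth projective threefold $X$ with $K_X$ effective and
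a continuous family of nef $\R$-divisors $P_\theta$, $\theta\in\R$, such
that $(X,0+P_\theta)$ has a log minimal model if and only if $\theta\in\Q$.
In every dimension at least three there is a smooth projective variety with
effective canonical divisor $K$ and a nef $\R$-divisor $P$ such that $K+P$
has no minimal model.
\item There are a smooth projective threefold $X$ with $K_X\sim0$, a smooth
prime divisor $R$ and a nef $\R$-divisor $P$ such that $(X,bR+P)$ has no
log minimal model for any $0<b<1$.
\item There are a smooth projective fourfold $Z$, a smooth prime divisor
$S$ and a nef and big $\R$-divisor $M$ such that $K_Z+S+M$ is big and
$(Z,S+M)$ has no log minimal model.
\end{enumerate}
For the counterexamples in \textup{(1)} and \textup{(2)}, every MMP
continues to an infinite sequence of flips, although the adjoint divisor
has a Nakayama--Zariski decomposition with nef positive part.
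\end{mthm}

This disproves \cite[Conjecture~1.3]{HW}, already for projective threefolds
and for the MMP with scaling. Part (3) shows that ``klt'' cannot be
replaced by ``lc'' in Corollary \ref{B}(3),(4). The examples say nothing
about termination for ordinary pairs.

\subsection{Inputs and credit}
Theorem \ref{D} uses only standard published results. Theorem \ref{A} and
its corollaries do not use non-vanishing or abundance. They do depend on
one result which is so far available only in preprint form, namely OpenAI's
Theorem \ref{V} below. We quote it and do not reprove it.

The strategy of the proof of Theorem \ref{A} is that of OpenAI, as
presented in \cite{HW}: discrepancies converge uniformly, and a
countability argument bounds Cartier indices. Lemma \ref{limit} is an
algebraic version of \cite[\S\S2--3]{HW}. We add two things. First, we run
the argument directly on every stratum. This replaces special termination,
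whose usual proof is not available without the NQC hypothesis. Second, we
control all classes in the smallest rational subspace containing the
adjoint class, which lets us treat irrational classes (Steps 3--5 of
Section \ref{proofA}).

\section{Preliminaries}

We follow \cite{KM,BZ}. Log minimal models are meant as in \cite{Ha}: the
model $X'$ is $\Q$-factorial, extracted divisors get coefficient one, the
adjoint divisor $D'$ is nef, and the discrepancies of contracted divisors
strictly increase. On a common resolution $p\colon W\to X$,
$q\colon W\to X'$, the negativity lemma then gives
\begin{equation}\label{model}
p^*D\equiv q^*D'+F,\qquad D'\text{ nef},\qquad
F\ge0\text{ and $q$-exceptional}.
\end{equation}

Except in Theorem \ref{V}, a \emph{valuation} of a variety $Y$ is
$v=m\ord_F$, where $F$ is a prime divisor over $Y$ and $m$ is a positive
integer. Its log discrepancy $A_{Y,\Delta}(v)$ is $m$ times that of $F$.
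If $Y$ is smooth projective of dimension $d$, $H$ is very ample and
$G\ge0$, then
\begin{equation}\label{degree}
v(G)\le (G\cdot H^{d-1})\,A_Y(v).
\end{equation}
Indeed, the multiplicities of $G$ are at most its degree, and an effective
divisor with all multiplicities at most one is lc \cite[9.5.13]{La}.

Let $(X,S)$ be dlt with $S$ reduced, and let $T$ be a stratum. Then $T$ is
normal and $(K_X+S)|_T=K_T+\Delta_T$ with $(T,\Delta_T)$ dlt. This pair is
klt on the complement $T^\circ$ of the strata properly contained in $T$.
Intersections of strata are unions of strata. See \cite[4.16--4.19]{Ko}.

\begin{thm}[OpenAI; see {\cite[Theorem~4.1]{HW}}]\label{V}
Let $(V_j,o_j)$ be a sequence of algebraic Gorenstein klt germs of a fixed
dimension $d$. Suppose that a finite cyclic group acts on an affine
representative of $V_j$, fixes $o_j$, and admits a semi-invariant generator
of the canonical sheaf at $o_j$. Let $\gamma_j$ be any element of this
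group. After passing to a subsequence, there are $C>0$, an integer $l>0$,
and divisorial valuations $w_j$ centred at $o_j$, not necessarily integer
valued, such that $A_{V_j}(w_j)\le C$ and
\[
w_j(h)\equiv l\alpha \pmod\Z
\]
for every nonzero semi-invariant rational function $h$ with
$\gamma_j^*h=e^{2\pi\sqrt{-1}\alpha}h$.
\end{thm}

This is stated in \cite{HW} for $d\ge2$. For $d=1$, let $\gamma_j$ act on
the cotangent line by $e^{2\pi\sqrt{-1}a}$ with $0<a\le1$, and take
$w_j=a\ord_{o_j}$ and $C=l=1$.

\begin{lem}\label{local}
Let $(X_j,S_j)$ be $\Q$-factorial dlt pairs with $S_j$ reduced. Let $T_j$
be strata of a fixed dimension $d\ge1$, and let $x_j\in T_j^\circ$ be
closed points. Let $\Lambda_j\subset\Cl(\cO_{X_j,x_j})$ be finite subgroups
and $\chi_j\colon\Lambda_j\to\R/\Z$ homomorphisms. After passing to a
subsequence, there are $C>0$, an integer $l>0$, and valuations $v_j$ of
$T_j$ centred at $x_j$, such that
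\[
A_{T_j,\Delta_{T_j}}(v_j)\le C,\qquad
v_j(N|_{T_j})\equiv l\chi_j([N])\pmod\Z
\]
for every integral divisor $N$ with $[N]\in\Lambda_j$ and
$T_j\not\subset\Supp N$.
\end{lem}

\begin{proof}
We drop the index $j$ and shrink $X$ around $x$. Enlarge $\Lambda$ so that
it contains $[K_X+S]$, and extend $\chi$. Write $\Lambda$ as a direct sum
of cyclic groups generated by classes $[N_a]$ of order $d_a$, with
$d_aN_a=\operatorname{div}f_a$. Let $\pi\colon\tilde X\to X$ be the
normalization of $X$ in the field obtained by adjoining all $f_a^{1/d_a}$.

This cover is \'etale over the smooth locus and has Galois group
$\Hom(\Lambda,\R/\Z)$. If $[N]\in\Lambda$, then $\pi^*N$ is, over a
neighbourhood of $x$, the divisor of a semi-invariant function $\varphi_N$
of character $[N]$. No semi-invariant with nontrivial character is a unit
along $\pi^{-1}(x)$, since the corresponding class is nonzero. Hence
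$\pi^{-1}(x)$ is a single point $o$.

The pair $(\tilde X,\tilde S=\pi^*S)$ is dlt, and its strata are the
components of the preimages of strata \cite[5.20]{KM}. All components of
$V=\pi^{-1}(T)$ contain $o$. Two different components would meet in smaller
strata through $o$, contrary to $x\in T^\circ$. So $V$ is a stratum, and
$(V,\Delta_V)$ is klt near $o$.

As $K_{\tilde X}+\tilde S$ is Cartier, $\Delta_V$ is integral, hence zero.
Thus $V$ is Gorenstein and klt, and $K_V=\pi^*(K_T+\Delta_T)$. The residue
of a semi-invariant generator of $\cO(K_{\tilde X}+\tilde S)$ is a
semi-invariant generator of $\omega_V$.

Apply Theorem \ref{V} to the Galois element $\gamma=\chi$ and the group it
generates, and put $v=w|_{\C(T)}$. The congruence for invariant functions
shows that $v$ is integer valued. We have $A_{T,\Delta_T}(v)=A_V(w)$ by the
ramification formula, and $v(N|_T)=w(\varphi_N|_V)$.
\end{proof}

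\section{Monotone sequences of divisors}

\begin{lem}\label{limit}
Let $Y$ be smooth projective of dimension $d$, and let $H$ be very ample.
For $i\ge0$ let $\mu_i\colon Y_i\to Y$ be a birational morphism from a
smooth projective variety, and let $F_i\ge0$ be an $\R$-divisor on $Y_i$
with $\mu_i^*H-F_i$ nef. Suppose that $g_i(v)=v(F_i)$ is non-decreasing in
$i$ for every valuation $v$, and put $g=\lim g_i$. Then:
\begin{enumerate}
\item There are $\varepsilon_i\to0$ such that
$0\le g-g_i\le\varepsilon_iA_Y$.
\item There is a countable set $\mathcal E\subset\R$ containing the limit of
every convergent sequence $g(v_j)$ for which $A_Y(v_j)$ is bounded.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We may assume that each $F_i$ has snc support. Fix an integer $s>0$ and
put
\[
\cJ_i=\mu_{i*}\cO(K_{Y_i/Y}-\lfloor sF_i\rfloor)
=\{h\in\cO_Y: v(h)+A_Y(v)>sg_i(v)\text{ for all }v\}.
\]
These ideals decrease with $i$. Kawamata--Viehweg vanishing gives
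$H^q(Y,\cJ_i(K_Y+mH))=0$ for $q>0$ and $m>s$. By Castelnuovo--Mumford
regularity, $\cJ_i(K_Y+(s+d+1)H)$ is globally generated. Its spaces of
sections form a decreasing chain in a fixed finite-dimensional space. Hence
$\cJ_i$ equals a fixed ideal $\cJ$ for $i\gg0$.

We claim that $v(\cJ_i)\le sg_i(v)$. As $-F_i$ is $\mu_i$-nef and $Y$ is
smooth, $F_i$ is a limit of $\Q$-divisors $F'\ge F_i$, with fixed support,
such that $-F'$ is $\mu_i$-ample. For sufficiently divisible $m$ there is
an ideal $\mathfrak a$ on $Y$ with $\mathfrak a\cO_{Y_i}=\cO(-msF')$.
Subadditivity \cite[9.5.20]{La} gives
\[
\mathfrak a\subset\cJ(\mathfrak a)\subset\cJ(\mathfrak a^{1/m})^m
\subset\cJ_i^m .
\]
So $v(\cJ_i)\le sv(F')$, and the claim follows on letting $F'\to F_i$.

For $k\ge i\gg0$ we get
$sg_k(v)\le v(\cJ)+A_Y(v)\le sg_i(v)+A_Y(v)$. Thus $g-g_i\le A_Y/s$ for
$i\gg0$. Together with \eqref{degree} for the remaining indices, this
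proves (1).

(2) Choose a tower $\cdots\to W_1\to W_0\to Y$ of smooth projective
birational models, with $W_m$ dominating $Y_m$. Choose it together with
reduced snc divisors $\Sigma_m$ on $W_m$ containing the preimages of
$\Supp F_m$ and of $\Sigma_{m-1}$. Let $\mathcal E$ be the additive group
generated by the numbers $g(\ord_Q)$, where $Q$ runs over the components of
all $\Sigma_m$. It is countable.

Suppose that $A_Y(v_j)\le C$. Then
$v_j(K_{W_m/Y})+v_j(\Sigma_m)\le C$. After passing to a diagonal
subsequence, the non-negative integers $v_j(K_{W_m/Y})$ and $v_j(Q)$, for
$Q\subset\Sigma_m$, are eventually constant in $j$. Call their values $b_m$
and $c_Q$.

The sequence $b_m$ is non-decreasing and bounded, so it is constant for
$m\ge m_0$. For such $m$ and $j\gg0$, the centre of $v_j$ is not contained
in the exceptional locus of $W_{m+1}\to W_m$. Hence $c_Q$ is unchanged when
$Q$ is replaced by its strict transform. So the integers
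$\sum_{Q\subset\Sigma_m}c_Q\le C$ are non-decreasing for $m\ge m_0$, and
after increasing $m_0$ they are constant. Then only strict transforms of
components of $\Sigma_{m_0}$ can have $c_Q\neq0$, and
\[
\lim_jg_m(v_j)=\sum_{Q\subset\Sigma_{m_0}}c_Q\,g_m(\ord_Q)\qquad(m\ge m_0).
\]
Letting $m\to\infty$ and using (1), we get
$\lim_jg(v_j)=\sum c_Q\,g(\ord_Q)\in\mathcal E$.
\end{proof}

\section{Proof of Theorem \ref{A}}\label{proofA}

Put $D=K_X+S+\Theta$, and let $H$ be the ample scaling divisor. Write
$\Theta\equiv\sum r_kL_k$ with $r_k>0$ and $L_k$ log pseudo-effective
$\Q$-divisors. For $t>0$ choose $0\le G_t\equiv\Theta+tH$ with
$(X,S+(1+\eta)G_t)$ lc. Then $G_t$ contains no stratum. For
$0\le\eta'<\eta$, the pair $(X,S+(1+\eta')G_t)$ is dlt and has the same lc
centres as $(X,S)$.

For $t>0$ and $0<\delta\ll t$ we have
\[
D+tH\equiv K_X+(1-\delta)S+G_{t/2}+(\tfrac t2H+\delta S).
\]
This is the class of a klt pair with big boundary. By
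\cite[Corollary~1.4.2]{BCHM}, the $D$-MMP with scaling of $H$ can be run,
and it has only finitely many steps with scaling number greater than $t$.

Suppose that $X=X_0\dashrightarrow X_1\dashrightarrow\cdots$ is an infinite
such MMP. A subscript $i$ denotes the transform on $X_i$. Step $i$
contracts a ray $R_i$ by a morphism $X_i\to Z_i$, and
\[
D_i+\lambda_iH_i\text{ is nef},\qquad
(D_i+\lambda_iH_i)\cdot R_i=0,\qquad D_i\cdot R_i<0.
\]
The numbers $\lambda_i>0$ are non-increasing and tend to $0$. Let
$\Omega_i\subset Z_i$ be the image of the exceptional locus.

Any finite part of this MMP is a $(K_X+S+G_t)$-MMP for small $t$. So
$(X_i,S_i)$ is dlt. Moreover, $X_i\dashrightarrow X$ is an isomorphism at
the generic point of each stratum of $(X_i,S_i)$, and takes it to a stratum
of $(X,S)$ \cite[3.38, 3.44]{KM}. Call a stratum $T$ of $(X,S)$
\emph{persistent} if every step is an isomorphism at its generic point. For
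$i\gg0$, the strata of $(X_i,S_i)$ are exactly the transforms $T_i$ of the
persistent strata.

We prove the following by induction on $\dim T$.
\begin{quote}
$(*)$ If $T$ is persistent, then the image of $T_i$ in $Z_i$ is disjoint
from $\Omega_i$ for all $i\gg0$.
\end{quote}
For $T=X$ this is absurd, so $(*)$ proves the theorem.

The case $\dim T=0$ is clear. Let $\dim T\ge1$. Choose $m$ such that for
all $i\ge m$ every stratum of $(X_i,S_i)$ is persistent and the conclusion
of $(*)$ holds for the strata properly contained in $T_i$. From then on,
every step is an isomorphism near these smaller strata. So the condition
that a valuation of $T$ be centred at a point of $T_i^\circ$ does not
depend on $i\ge m$. Call such valuations \emph{interior}.

Put $a_i(v)=A_{T_i,\Delta_{T_i}}(v)\ge0$. Fix a projective log resolution
$Y$ of $(T_m,\Delta_{T_m})$ which also dominates $T$.

\subsection*{Step 1: comparison of pull-backs}
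Let $L$ be an $\R$-divisor on $X$ with $T\not\subset\Supp L$, and let $v$
be a valuation of $T$. Define
\[
e_i(L,v)=v(L|_T)-v(L_i|_{T_i}).
\]
Take a common resolution $q_j\colon W\to X_j$, $j\le i+1$, which is an
isomorphism over the generic point of $T$. Then $e_i(L,v)$ is the value of
$v$ on the restriction of $q_0^*L-q_i^*L_i$ to the strict transform of $T$.
By the negativity lemma this divisor is zero if $L\equiv0$. So
$e_i(\cdot,v)$ defines a linear function on $N^1(X)_\R$. Adjunction gives
\begin{equation}\label{adj}
e_i(K_X+S,v)=a_i(v)-a_0(v).
\end{equation}

Put $f_i(v)=e_i(D,v)$ and $\delta_i=f_{i+1}-f_i$. The divisor
$q_i^*D_i-q_{i+1}^*D_{i+1}$ is effective and anti-nef over $Z_i$, and it is
negative on some curve over each point of $\Omega_i$. By \cite[3.39]{KM},
its support is the whole preimage of $\Omega_i$. Therefore
\begin{equation}\label{pos}
\delta_i(v)\ge0,\quad\text{with strict inequality if the centre of $v$ on
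$Z_i$ lies in }\Omega_i .
\end{equation}
If $L_i\cdot R_i=0$, then $q_i^*L_i=q_{i+1}^*L_{i+1}$. By linearity,
\begin{equation}\label{prop}
e_{i+1}(L,v)-e_i(L,v)=\frac{L_i\cdot R_i}{D_i\cdot R_i}\,\delta_i(v)
\qquad\text{for all }L.
\end{equation}

\subsection*{Step 2: uniform convergence}
By \eqref{prop},
\[
g_i(v):=e_i(D+\lambda_iH,v)
=\sum_{j<i}\Bigl(1-\frac{\lambda_i}{\lambda_j}\Bigr)\delta_j(v).
\]
Hence $0\le g_i\le g_{i+1}$. Put $g=\lim g_i$. Since $\lambda_i\to0$, we
have $g_i\le f_i\le g$.

Choose a very ample $H_Y$ on $Y$ such that $H_Y-(D+\lambda_0H)|_Y$ is nef.
On a resolution $\mu_i\colon Y_i\to Y$ dominating $T_i$ we have
$g_i(v)=v(F_i)$, where $F_i\ge0$ is the difference of the pull-backs of
$(D+\lambda_iH)|_T$ and $(D_i+\lambda_iH_i)|_{T_i}$. The second of these is
nef, so $\mu_i^*H_Y-F_i$ is nef. Lemma \ref{limit} gives
$\varepsilon_i\to0$ with
\begin{equation}\label{unif}
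0\le\delta_i\le g-f_i\le\varepsilon_iA_Y .
\end{equation}
It also gives a countable set $\mathcal E$ such that
\begin{equation}\label{count}
i_j\to\infty,\quad \sup_jA_Y(v_j)<\infty,\quad f_{i_j}(v_j)\to e
\qquad\Longrightarrow\qquad e\in\mathcal E .
\end{equation}

\subsection*{Step 3: bounds on a rational subspace}
Let $U\subset N^1(X)_\R$ be the span of $K_X+S$ and the $L_k$. It is
defined over $\Q$ and contains $D$. We claim that there are constants $c$
and $c_L$, for $L\in U$, such that
\begin{equation}\label{bound}
A_Y(v)\le c\,a_i(v),\qquad |e_i(L,v)|\le c_L\,a_i(v)
\end{equation}
for all $i\ge m$ and all interior $v$.

Choose $0<\eta'<\eta$ so small that $X\dashrightarrow X_m$ is a
$(K_X+S+(1+\eta')G_t)$-MMP for all small $t$. This pair stays dlt on $X_m$,
so adjunction gives $(1+\eta')v(G_{t,m}|_{T_m})\le a_m(v)$. For
$t\le\lambda_i$, formula \eqref{prop} gives
$e_i(D+tH,v)\ge e_m(D+tH,v)$. Using \eqref{adj}, we get for small $t$
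\[
a_i(v)\ \ge\ a_i(v)-v(G_{t,i}|_{T_i})\ \ge\ a_m(v)-v(G_{t,m}|_{T_m})
\ \ge\ \frac{\eta'}{1+\eta'}\,a_m(v).
\]
The pair $(T_m,\Delta_{T_m})$ is klt on $T_m^\circ$, and $Y$ is a log
resolution of it. So there is $\epsilon>0$ with $a_m(v)\ge\epsilon A_Y(v)$
for all interior $v$. This proves the first inequality.

For $0<t\le1$ choose $0\le G\equiv L_k+tH$ with $T\not\subset\Supp G$. The
degree of $G|_Y$ is bounded independently of $t$. By \eqref{degree} there
is a constant $c'$ with
\[
e_i(L_k+tH,v)\le v(G|_T)\le c'A_Y(v).
\]
Letting $t\to0$ gives $e_i(L_k,v)\le cc'a_i(v)$. On the other hand,
\[
\sum_kr_ke_i(L_k,v)=f_i(v)-a_i(v)+a_0(v)\ge-a_i(v).
\]
Since all $r_k$ are positive, each $|e_i(L_k,v)|$ is at most a constant
times $a_i(v)$. The same holds for $K_X+S$ by \eqref{adj}, because $a_0$ is
at most a constant times $A_Y$ by \eqref{degree}. This proves
\eqref{bound}.

Choose Cartier divisors $N^1,\dots,N^p$ on $X$, with supports not
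containing $T$, whose classes form a basis of the smallest rational
subspace containing $D$. This subspace lies in $U$. Write
$D\equiv\sum\rho_kN^k$. By minimality, the $\rho_k$ are linearly
independent over $\Q$. Put $\mathbf e_i(v)=(e_i(N^k,v))_k\in\R^p$. For
interior $v$ and $i\ge m$ we have
\begin{equation}\label{vec}
f_i(v)=\langle\rho,\mathbf e_i(v)\rangle,\qquad
\|\mathbf e_i(v)\|\le c''a_i(v),\qquad
\mathbf e_i(v)\equiv-\bigl(v(N^k_i|_{T_i})\bigr)_k \bmod\Z^p,
\end{equation}
with a constant $c''$.

\subsection*{Step 4: bounded denominators}
We claim that there is an integer $\ell>0$ such that all $\ell N_i^k$ are
Cartier along $T_i^\circ$ for all $i\ge m$.

Suppose not. Then there are $i_j\to\infty$ and closed points
$x_j\in T_{i_j}^\circ$ such that the finite subgroups
$\Lambda_j\subset\Cl(\cO_{X_{i_j},x_j})$ generated by the $N^k_{i_j}$ have
order tending to infinity. Evaluation on these generators embeds
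$\mathsf G_j=\Hom(\Lambda_j,\R/\Z)$ in $(\R/\Z)^p$. After passing to a
subsequence, $\mathsf G_j$ converges in the Hausdorff metric to a closed
subgroup $\mathsf G$.

The groups $\mathsf G_j$ contain nonzero elements tending to $0$. Taking
multiples, we see that $\mathsf G$ has elements at every sufficiently small
distance from $0$. Thus $\mathsf G$ has positive dimension, and so it
contains a circle $\R u \bmod \Z^p$ with $0\ne u\in\Z^p$.

Let $\alpha\in\R$ be arbitrary, and choose $\chi_j\in\mathsf G_j$ tending
to $\alpha u$. Along a subsequence, Lemma \ref{local} gives an integer
$l>0$ and interior valuations $v_j$ such that $a_{i_j}(v_j)$ is bounded and
$\mathbf e_{i_j}(v_j)\equiv-l\chi_j$ modulo $\Z^p$. By \eqref{vec} these
vectors are bounded. Along a further subsequence they therefore converge to
$z-l\alpha u$ for some $z\in\Z^p$. By \eqref{bound}, $A_Y(v_j)$ is bounded.
So \eqref{count} gives
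\[
\langle\rho,z\rangle-l\alpha\langle\rho,u\rangle\in\mathcal E.
\]
Now $\langle\rho,u\rangle\ne0$, since the $\rho_k$ are independent over
$\Q$. As $z$, $l$ and the elements of $\mathcal E$ range over countable
sets, only countably many $\alpha$ satisfy such a relation. This
contradiction proves the claim. In particular
$\mathbf e_i(v)\in\ell^{-1}\Z^p$ for all interior $v$ and all $i\ge m$.

\subsection*{Step 5: conclusion}
The varieties $T_i$ and $T_{i+1}$ have the same image in $Z_i$. Suppose
that it meets $\Omega_i$ for infinitely many $i\ge m$.

By \eqref{adj} and \eqref{prop}, the function $a_{i+1}-a_i$ is a constant
multiple of $\delta_i\ge0$. So there is $i'\in\{i,i+1\}$ with
$a_{i'}=\max(a_i,a_{i+1})$ on all valuations. Choose a closed point of
$T_{i'}$ lying over $\Omega_i$. By the choice of $m$, it belongs to
$T_{i'}^\circ$.

Apply Lemma \ref{local} to these points with the trivial groups. For
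infinitely many $i$ we obtain interior valuations $v_i$, centred over
$\Omega_i$, such that $a_i(v_i)$ and $a_{i+1}(v_i)$ are both bounded. By
\eqref{vec} and Step 4, the vectors $\mathbf e_{i+1}(v_i)-\mathbf e_i(v_i)$
lie in a finite set. Hence $\delta_i(v_i)$ takes only finitely many values,
and these are positive by \eqref{pos}. But $\delta_i(v_i)\to0$ by
\eqref{unif} and \eqref{bound}. This contradiction proves $(*)$, and with
it Theorem \ref{A}. \qed

\section{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{B}]
We first treat (1)--(3). Let $p\colon W\to X$ be a log resolution on which
$M_W$ is nef, and write $K_W+B_W+M_W=p^*D$. Choose a $\Q$-divisor $F\ge0$
whose components are exactly the $p$-exceptional divisors with coefficient
less than one in $B_W$, and such that $B'=B_W+F$ has coefficients in
$(0,1)$ along them. Put
\[
S=\lfloor B'\rfloor,\qquad \Theta=B'-S+M_W,\qquad
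D_W=K_W+S+\Theta=p^*D+F.
\]
Then $\Theta$ is mild by Bertini's theorem. We show that a $D_W$-MMP with
ample scaling terminates.

In case (1), the components of $B'-S$ and all nef divisors are log
pseudo-effective, so $\Theta\in\Eff^+(W,S)$. In case (2), the class of
$\Theta$ is rational, and it is log pseudo-effective because it is mild. In
both cases Theorem \ref{A} applies.

In case (3) we have $S=0$ and $D_W\equiv\sum r_kL_k$, with $r_k>0$ and
$L_k$ pseudo-effective $\Q$-divisors. By \eqref{degree} and the convexity
of log canonicity, $\Theta'=\Theta+\epsilon D_W$ is mild for small
$\epsilon>0$. The pseudo-effective classes $\Theta$ and $L_k$ span the
rational subspace generated by $K_W$ and the $L_k$. The class $\Theta'$ is
a combination of them with all coefficients positive. So it lies in the
relative interior of the cone they generate, and it is a positive
combination of rational points of that cone. Thus $\Theta'\in\Eff^+(W)$,
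and Theorem \ref{A} applies to $K_W+\Theta'=(1+\epsilon)D_W$.

Since $D_W$ is pseudo-effective, the MMP ends on a model $W'$ on which its
transform $D'$ is nef. On a common resolution with maps $u$ to $W$ and $w$
to $W'$, write $u^*D_W=w^*D'+G$. Here $G\ge0$ is $w$-exceptional and
contains every divisor contracted by the MMP. The negativity lemma over $X$
gives $G\ge u^*F$. Hence $F$ is contracted, and every divisor on $W'$ which
is exceptional over $X$ has coefficient one. The equality
$(pu)^*D=w^*D'+(G-u^*F)$ now shows that $W'$ is a log minimal model of
$(X,B+M)$.

In case (4), $(X,(1+\eta)(B+M))$ is generalized klt for some $\eta>0$. For
$H$ ample, $M_W+p^*H$ is nef and big. It is therefore numerically
equivalent to a general ample divisor plus an arbitrarily small multiple of
a fixed effective divisor. Pushing forward shows that $B+M$ is mild. Apply
Theorem \ref{A} on $X$ with $S=0$.
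\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
On a log resolution $W$ we have $A_{X,B}\ge\epsilon A_W$ for some
$\epsilon>0$. So \eqref{degree} gives $c(L)>0$.

Let $s<c<c(L)$, and suppose that $(X,B+cG)$ is lc. With
$\tau=(1+\eta)s/c$ we have
\[
(1+\eta)(B+sG)=\tau(B+cG)+(1-\tau)\Bigl(1+\frac{\eta}{1-\tau}\Bigr)B.
\]
For small $\eta>0$, independent of $G$, this is a convex combination of lc
boundaries. Hence $B+sL$ is mild. It lies in $\Eff^+(X)$, so Theorem
\ref{A} applies. In (1), and in (2) with $1<s<c(L)$, the class of
$K_X+B+sL$ is a positive multiple of $L$.
\end{proof}

\section{The counterexamples}

This section does not use Theorem \ref{V}.

\subsection{Construction}
Let $k\in\{3,4\}$. Let $E=\C/\Z[e^{2\pi\sqrt{-1}/k}]$, with $\mu_k$ acting
by multiplication. Let $\Gamma$ be the smooth projective plane curve with
affine equation $x^k+y^k=1$, with $\mu_k$ acting by multiplication on $y$.
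This action fixes the $k$ points $t_1,\dots,t_k$ where $y=0$, and is free
elsewhere.

Let $\mu_k$ act diagonally on $E\times E\times\Gamma$. Only finitely many
points have nontrivial stabilizer, and each stabilizer acts on the tangent
space by scalars. Blow up these points, and let $X$ be the quotient of the
blow-up by $\mu_k$. The stabilizers now act by reflections, so $X$ is a
smooth projective threefold.

The exceptional divisors give disjoint planes $F_a\subset X$ with normal
bundle $\cO(-d_a)$, where $d_a$ is the order of the stabilizer. The strict
transform of $E\times E\times\{t_j\}$ gives a smooth surface
$R_j\subset X$. These surfaces are disjoint, and each is the minimal
resolution of $(E\times E)/\mu_k$. Each $F_a$ meets exactly one $R_j$,
transversally, in a line $C_a$. The curves $C_a\subset R_j$ are the
exceptional curves of the resolution, and $C_a^2=-d_a$ on $R_j$. The origin
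of $E\times E$ gives a curve with $d_a=k$ on every $R_j$.

Let $z_1,z_2$ be flat coordinates on $E\times E$, centred at a blown-up
point. In the chart $(z_1,z_2,y)=(u,uz',uy')$, the functions
$(u^{d_a},z',y')$ are coordinates on $X$. Since $y^k=u^k(y')^k$, the fibre
of $X\to\Gamma/\mu_k$ containing $R_j$ is $kR_j+\sum(k/d_a)F_a$, the sum
being over the planes meeting $R_j$. Hence
\begin{equation}\label{normal}
R_j|_{R_j}\equiv-\sum_{C_a\subset R_j}\frac1{d_a}\,C_a .
\end{equation}
The form $dx/y^2$ on $\Gamma$ has divisor $(k-3)\sum t_j$. The form
$dz_1\wedge dz_2\wedge dx/y^2$ is invariant, and in the same chart it is a
unit times $u^{k-1}(y')^{k-3}\,du\wedge dz'\wedge dy'$. Hence
\begin{equation}\label{canonical}
K_X\sim0\quad(k=3),\qquad\qquad
K_X\sim\sum_jR_j+\sum_{d_a=2}F_a\quad(k=4).
\end{equation}

On $E\times E$, let $\Phi_1=\{0\}\times E$, $\Phi_2=E\times\{0\}$, and let
$\Phi_3$ be the diagonal. For $\theta\in\R$ put
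\[
Q_\theta=(1-\theta)\Phi_1+(\theta^2-\theta)\Phi_2+\theta\Phi_3 .
\]
Its Hermitian form is a positive multiple of $|z_1-\theta z_2|^2$. So
$Q_\theta$ is nef and $Q_\theta^2=0$. Also
\begin{equation}\label{ratio}
Q_\theta\cdot\Phi_2=1,\qquad Q_\theta\cdot(\Phi_1+\Phi_2-\Phi_3)=2\theta .
\end{equation}
The divisor $Q_\theta$ is invariant, so it descends to a nef $\R$-Cartier
divisor on $(E\times E)/\mu_k$. Let $P_\theta$ be the pull-back of that
divisor to $X$.

\subsection{The obstruction}
In this subsection $\theta$ is irrational and $P=P_\theta$.

Every curve $C$ on $E\times E$ is nef. If $Q_\theta\cdot C=0$, the Hodge
index theorem makes $Q_\theta$ proportional to $C$, contrary to
\eqref{ratio}. Therefore
\begin{equation}\label{trivial}
\text{the only curves on $R_j$ of $P$-degree zero are the curves $C_a$.}
\end{equation}

Call a divisor \emph{admissible} if it has the form
$\sum b_jR_j+\sum c_aF_a$ with $b_j,c_a\ge0$ and with $c_a=0$ whenever
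$d_a=k$.

\begin{lem}\label{rigid}
Let $N'$ be admissible. If the restriction of $P+N'$ to every $R_j$ and
every $F_a$ is pseudo-effective, then $N'=0$.
\end{lem}

\begin{proof}
Put $R=R_j$ and $P_R=P|_R$. By \eqref{normal},
\[
(P+N')|_R\equiv P_R+\sum_{C_a\subset R} x_aC_a,\qquad x_a=c_a-b_j/d_a .
\]
Let $P^++N^-$ be the Zariski decomposition of this class. The class is
orthogonal to the nonzero nef class $P_R$, so
$P^+\cdot P_R=N^-\cdot P_R=0$. By the Hodge index theorem, $P^+$ is a
multiple of $P_R$. By \eqref{trivial}, $N^-=\sum y_aC_a$ with $y_a\ge0$.
Intersecting with $C_a$ gives $x_a=y_a\ge0$.

Taking $a$ with $d_a=k$, we get $b_j=0$. This holds for every $j$, so
$(P+N')|_{F_a}$ has degree $-d_ac_a$. Hence $c_a=0$ for every $a$.
\end{proof}

\begin{prop}\label{none}
Let $N$ be admissible, with some $R_j$ in its support, and let
$D\equiv P+N$. Then there is no normal projective variety $X'$ birational
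to $X$ with an $\R$-Cartier divisor $D'$ satisfying \eqref{model}.
Moreover, $N$ is the negative part of the Nakayama--Zariski decomposition
of $D$.
\end{prop}

\begin{proof}
Suppose that \eqref{model} holds. Put
\[
\Xi=p^*N-F\equiv q^*D'-p^*P .
\]
Then $-\Xi$ is $q$-nef and $q_*\Xi\ge0$. The negativity lemma gives
$\Xi\ge0$. So $N'=p_*\Xi$ satisfies $0\le N'\le N$, and it is admissible.
Since $\Xi$ is $p$-nef, the negativity lemma also shows that the
$p$-exceptional divisor $p^*N'-\Xi$ is effective. Now
\[
p^*(P+N')\equiv q^*D'+(p^*N'-\Xi)
\]
has pseudo-effective restriction to the strict transform of every prime
divisor of $X$. By Lemma \ref{rigid}, $N'=0$. As $0\le\Xi\le p^*N'$, we get
$\Xi=0$.

Thus $F=p^*N$ and $q^*D'\equiv p^*P$. The first equality shows that the
strict transform of $R_j$ is $q$-exceptional, so it is covered by curves
contracted by $q$. By the second, these curves have $p^*P$-degree zero.
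This contradicts \eqref{trivial}.

For the last assertion, the negative part is at most $N$ because $P$ is
nef. So the positive part is $P+N'$ with $N'$ admissible. Its restriction
to every prime divisor is pseudo-effective \cite[Proposition~2.4]{Bo}, and
Lemma \ref{rigid} gives $N'=0$.
\end{proof}

\subsection{Proof of Theorem \ref{D}}
(1) Take $k=4$. For irrational $\theta$, apply Proposition \ref{none} to
the canonical divisor $N$ in \eqref{canonical}.

For rational $\theta=a/b$, the class $P_\theta$ is a positive multiple of
the fibre class of the morphism $X\to E/\mu_4\cong\mathbb P^1$ induced by
$bz_1-az_2$. So $P_\theta$ is numerically equivalent to a klt boundary, and
the threefold log MMP gives a minimal model.

In dimension $n>3$, let $J$ be an abelian variety of dimension $n-3$ with
an ample divisor $H_J$, and let $\theta$ be irrational. On $X\times J$ use
the sum of the pull-backs of $P_\theta$ and $H_J$ as the nef divisor. Lemma
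\ref{rigid} holds for the divisors $R_j\times J$ and $F_a\times J$, by
restriction to a very general fibre over $J$. Curves of degree zero on
$R_j\times J$ lie in $\bigcup_a C_a\times J$. So the proof of Proposition
\ref{none} applies unchanged.

(2) Take $k=3$, $\theta$ irrational, $R=R_1$ and $N=bR$, and apply
Proposition \ref{none}.

The counterexamples in (1) and (2) are $\Q$-factorial generalized klt
pairs. For such pairs the steps of the MMP exist: after adding a small
ample divisor they are steps for an ordinary klt pair \cite[\S4]{BZ}. The
adjoint divisor is pseudo-effective, so no MMP ends with a Mori fibre
space. By Proposition \ref{none}, none ends with a minimal model. There are
only finitely many divisorial contractions, so every MMP continues to an
infinite sequence of flips.

(3) Let $X$, $P=P_\theta$ and $N\sim K_X$ be the threefold data of (1),
with $\theta$ irrational. Let $H$ be an ample Cartier divisor on $X$, and
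let $\pi\colon Z=\mathbb P(\cO_X\oplus\cO_X(H))\to X$. There are disjoint
sections $S$ and $S_\infty\sim S+\pi^*H$, where $S_\infty$ is nef and big
and $K_Z+S+S_\infty\sim\pi^*K_X$. Put $M=\pi^*P+2S_\infty$. Then
\[
D=K_Z+S+M\equiv(\pi^*P+S_\infty)+\pi^*N
\]
is big, and its restriction to $S\cong X$ is $K_X+P$.

Suppose that $Z'$ is a log minimal model, and use the notation of
\eqref{model}. Since $\pi^*P+S_\infty$ is nef, the negativity lemma gives
$F\le p^*\pi^*N$, as in the proof of Proposition \ref{none}. So the strict
transform $S_W$ of $S$ is not a component of $F$, and $S$ is not contracted
on $Z'$. We may assume that $S_W$ is smooth.

Let $S'$ be the normalization of the image of $S$ in $Z'$. Generalized
adjunction gives $D'|_{S'}=K_{S'}+B_{S'}+M_{S'}$ with $B_{S'}\ge0$
\cite[Remark~4.8]{BZ}. For every prime divisor $Q$ on $S'$, comparing log
discrepancies gives
\[
1\ \ge\ 1-\operatorname{coeff}_QB_{S'}\ =\ A_S(\ord_Q)+\ord_Q(F|_{S_W})
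\ \ge\ 1+\ord_Q(F|_{S_W}).
\]
So the effective divisor $F|_{S_W}$ is exceptional over $S'$. Restricting
\eqref{model} to $S_W$ now contradicts Proposition \ref{none}. \qed

\end{document}
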